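\documentclass[preprint,12pt]{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\twr}{\mathbf{twr}}
\newcommand{\df}{\mathrm{def}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nclaim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{frontmatter}
\title{Tower-type bounds are necessary for arithmetic removal over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2017, Fox and Lov\'asz \cite{fl} proved that Green's arithmetic triangle removal lemma holds with polynomial bounds in vector spaces over a fixed finite field, and with Sauermann \cite{fls} they extended this to longer equations. For general systems of equations, on the other hand, the known bounds are of tower type or worse, although no system was known to need more than a polynomial. This paper shows that, for every prime $p$, there is a partition-regular system of complexity 1 whose ordinary, non-induced removal lemma in $\Fp^n$ requires a tower of height $\Omega(\log(1/\epsilon))$. For this system the order of the height is best possible.
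\end{abstract}
\end{frontmatter}

\section{Introduction}

Arithmetic removal lemmas originate in the work of Green \cite{green}, as analogues of the triangle removal lemma for graphs \cite{rs}. They say that a set with few solutions to a system of linear equations is close to a set with none. This paper concerns the quantitative relation between `few' and `close' in $\Fp^n$, where $p$ is a fixed prime.

\begin{definition}[Removal function]
Let $\cL=\{L_1,\dots,L_m\}$ be a system of linear forms in $\ell$ variables over $\Fp$. An \emph{instance} of $\cL$ in $A\subseteq\Fp^n$ is an $x\in(\Fp^n)^\ell$ with every $L_i(x)$ in $A$. Write $\Lambda_\cL(A)$ for the proportion of $x$ that are instances, and call $A$ \emph{$\cL$-free} if there are none. Let $\delta_\cL(\epsilon)$ be the infimum of $\Lambda_\cL(A)$ over all $n$ and all $A\subseteq\Fp^n$ that cannot be made $\cL$-free by deleting at most $\epsilon p^n$ elements.
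\end{definition}

\noindent The removal lemma is the statement that $\delta_\cL(\epsilon)>0$. It was proved for a single equation by Green, and in general by Kr\'al', Serra and Vena \cite{ksv2} and by Shapira \cite{shapira}. The proofs use regularity lemmas, and bound $1/\delta_\cL(\epsilon)$ by a tower of exponentials or something larger. Green's regularity lemma does require a tower \cite{green,hlms}, as does its application to popular differences \cite{fp}. For removal, however, the polynomial method does much better in the basic case.

\begin{theorem}[Polynomial removal for one equation \cite{fl,fls}]\label{thm:poly}
If $\cL$ parametrises the solutions of $x_1+\dots+x_m=0$, where $m\geq3$, then $\delta_\cL(\epsilon)\geq\epsilon^{C}$ for some $C=C(p,m)$.
\end{theorem}

Shapira \cite[Section 4]{shapira} asked which systems of equations have a polynomial removal lemma. In the integers, Behrend's construction rules this out even for a single equation. Over a fixed finite field, the lower bounds for $1/\delta_\cL$ in the literature \cite{bx,fl,ls} are, to our knowledge, all polynomial, leaving open the possibility that Theorem \ref{thm:poly} extends to every system. The main result of this paper shows that it fails as badly as possible within the following class.

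\begin{definition}[The system of a graph]
For a graph $F$ with an ordered vertex set, let $\cL_F=\{x_v-x_u: uv\in E(F),\ u<v\}$.
\end{definition}

\noindent These systems have complexity 1, that is, they are controlled by Fourier coefficients (see \cite[Section 1]{ftz}). They are also partition-regular, by the finite unions theorem, since their forms are sums of the differences of consecutive variables. Write $\twr(1)=2$ and $\twr(j+1)=2^{\twr(j)}$.

\begin{theorem}[Tower-type bounds for arithmetic removal]\label{main}
For every prime $p$, there are a graph $F$ and constants $c_0,C_0>0$ such that, for all sufficiently small $\epsilon>0$,
$$\twr\big(\lceil c_0\log(1/\epsilon)\rceil\big)\leq\frac1{\delta_{\cL_F}(\epsilon)}\leq\twr\big(\lceil C_0\log(1/\epsilon)\rceil\big).$$
Sets giving the lower bound exist in $\Fp^n$ for all sufficiently large $n$.
\end{theorem}

\noindent The new content is the lower bound. The upper bound follows from Fox's bound for graph removal \cite{fox} by a reduction of Kr\'al', Serra and Vena \cite{ksv1}.

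Regarding a set as a 2-colouring, one sees that a tower is also unavoidable in the induced removal lemmas of Fox, Tidor and Zhao \cite{ftz} and of Gladkova \cite{gladkova}, already for a single monochromatic pattern. Another consequence concerns property testing, where $\cL_F$-freeness was among the first non-linear properties shown to be testable with a number of queries independent of $n$ \cite{bcsx}.

\begin{corollary}
Let $F$ be as in Theorem \ref{main}. Suppose that an algorithm distinguishes, with probability $2/3$ and for all $n$, between $\cL_F$-free subsets of $\Fp^n$ and those that need more than $\epsilon p^n$ deletions. Then it makes $\twr(\Omega(\log(1/\epsilon)))$ membership queries, even if it is adaptive and has two-sided error.
\end{corollary}
\begin{proof}
Take the set $A$ constructed in Section \ref{section:proof}, with $n$ large. Put $\ell=|V(F)|$, $\delta=\Lambda_{\cL_F}(A)$ and $d=\lfloor\log_p(1/\delta)/2\ell\rfloor$. Let $T_1$ be a random invertible linear map, and let $T_2$ be a composition of random linear maps $\Fp^n\to\Fp^d\to\Fp^n$. The set $T_1^{-1}(A)$ needs more than $\epsilon p^n$ deletions. By the claim in Section \ref{section:proof}, each instance in $A$ is affinely independent, so $T_2^{-1}(A)$ is $\cL_F$-free with probability at least $1-p^{d\ell}\delta\geq1-\sqrt\delta$. Under either map, the images of $q$ adaptively chosen, linearly independent queries are within $qp^{q-d}$ of uniform in total variation. Hence $q\leq d/2$ queries do not suffice.
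\end{proof}

The proof of Theorem \ref{main} treats membership of a set as a test, and builds a system of tests in which short strings certify exponentially longer ones. It borrows two tools from the theory of probabilistic proofs: passing a curve through several queries \cite{almss}, and the sum-check reduction for circuits \cite{lfkn,gkr}. The argument is outlined in Section \ref{section:overview} and carried out in Sections \ref{section:tests}--\ref{section:proof}.

\section{Preliminaries}

Logarithms are to base 2, and implied constants depend only on $p$. Elements of $\Fp$ are called \emph{digits}. Distances between random variables are total variation distances between their laws.

\begin{definition}[Deficiency]
The \emph{deficiency} of a random element $X$ of a finite set $\Omega$ is $\df(X)=\log|\Omega|-\mathbb H(X)$, where $\mathbb H$ denotes Shannon entropy.
\end{definition}

\noindent We use the following standard facts (see \cite{ct}), in which $\mathbb I$ is mutual information.
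\begin{enumerate}[label=(D\arabic*)]
\item $\df(X,Y)=\df(X)+\df(Y)+\mathbb I(X;Y)$.
\item If $X$ is within $\eta$ of uniform, then $\df(X)\leq\eta\log|\Omega|+1$.
\item If the law of $Y$ given $X$ is always at most $K$ times a fixed law, then $\mathbb I(X;Y)\leq\log K$.
\item If $|S|\leq\epsilon|\Omega|$, then $\Prob(X\in S)\leq(\df(X)+1)/\log(1/\epsilon)$.
\end{enumerate}

The next three lemmas are also standard, and are proved in \ref{appendix}. The first two store a random variable in a nearly uniform string.

\begin{lemma}[Flat encoding]\label{lemma:flat}
Suppose that $Y$ takes at most $p^{m-1}$ values. There is a map $D$ from $\Fp^m$ onto the support of $Y$ such that a uniformly random element of $D^{-1}(Y)$ has deficiency at most $1$.
\end{lemma}

\begin{lemma}[Arithmetic coding]\label{lemma:coding}
Let $Y$ be a sequence of $N$ independent, identically distributed symbols, whose probabilities have a common denominator at most $N^2$. Let $\mathcal Y$ be a set of sequences, each of probability at least $p^{-K}$, with $\Prob(Y\notin\mathcal Y)\leq\eta$. There is a map $D$ on $\Fp^{2K}$, whose image contains $\mathcal Y$, such that
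\begin{enumerate}[label=(\roman*)]
\item the image of a uniform string is within $\eta+p^{-K}$ of $Y$;
\item a uniformly random element of $D^{-1}(Y)$, defined arbitrarily if there is none, is within $\eta+p^{-K}$ of uniform;
\item the fibres of $D$ are intervals, and $D$ and its fibres can be computed in time polynomial in $N+K$.
\end{enumerate}
\end{lemma}

Let $\K$ be a finite field containing $\Fp$. The \emph{multilinear extension} of a string indexed by $\{0,1\}^j$ is the multilinear polynomial over $\K$ that takes these values on $\{0,1\}^j$. It depends linearly on the string, and we add dummy variables to it when convenient. A \emph{circuit} consists of layers of digits, each digit being a fixed function of two digits in the previous layer. Its \emph{width} is the size of its largest layer. A polynomial-time computation on $N$ digits can be performed by a circuit of width and depth $N^{O(1)}$.

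\begin{lemma}[Sum-check for circuits \cite{lfkn,gkr}]\label{lemma:circuit}
Fix a circuit of width at most $2^k$ and depth $d$, and let $R=d(2k+1)$. To each input $\omega$ one can associate polynomials $P_0^\omega,\dots,P_R^\omega$ on $\K^{3k}$, of degree at most $4pk$, such that
\begin{enumerate}[label=(\roman*)]
\item $P_0^\omega$ and $P_R^\omega$ are the multilinear extensions of the input and the output, padded with zeros;
\item for each $i\geq1$ and each point $q$, the value $P_i^\omega(q)$ is a function of $P_{i-1}^\omega(q')$ and $P_{i-1}^\omega(q'')$, where the function and the points $q',q''$ depend only on $i$ and $q$.
\end{enumerate}
\end{lemma}

\section{Overview of the argument}\label{section:overview}

A \emph{configuration} on a graph $\Gamma$ assigns an element $x_u$ of a vector space $G$ to each vertex $u$. The \emph{view} of an edge $e=uv$ is $x_e=x_u-x_v$. Reversing an edge only changes the sign of its view, so we orient edges as convenient. Theorem \ref{main} will be deduced from the following version with several sets.

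\begin{prop}\label{prop:partite}
There is a complete multipartite graph $\Gamma$ with the following property. For every $J\geq1$, there are a finite $\Fp$-space $G$, sets $A_e\subseteq G$ for $e\in E(\Gamma)$, and a random configuration $x$, such that
\begin{enumerate}[label=(\roman*)]
\item $x_e\in A_e$ always, and $\df(x_e)=O(J)$, for every edge $e$;
\item the proportion of all configurations whose views lie in the sets $A_e$ is at most $1/\twr(J)$.
\end{enumerate}
\end{prop}

We call $x$ the \emph{planted} configuration. By (D4), it usually survives the deletion of a $2^{-CJ}$-proportion of $G$ from each $A_e$, for a large constant $C$. We think of $A_e$ as the set of views that pass some tests run by $e$. Together the tests must force a very rare event, while each planted view must look almost uniform. There are three steps.

\begin{enumerate}
\item Suppose that a trusted source gives advice to the edges. We show that they can then check that the configuration has prescribed views, of any length, while each edge learns only $O(1)$ bits about these views. To see the mechanism, let $p=2$ and suppose that $y$ is known to agree with $y^*$ on a hidden random half $Z$ of the coordinates. Reveal the string $r$ that agrees with $y^*$ exactly outside $Z$. This string is uniform, yet every error in $y$ lowers the number of agreements between $y$ and $r$. One count therefore extends correctness from half of the coordinates to nearly all. Different sets of edges take turns to do this.

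\item We replace the trusted source by writing the advice into further coordinates of $G$, where it must in turn be checked. Checking $n$ digits takes $O(n)$ digits of advice. However, the same advice can serve $M$ copies of a set of vertices, each copy checking a different piece of a longer string. For a large constant $M$, we obtain a sequence of \emph{stages}, each of which certifies the advice for a stage of twice its length.

\item Losing $O(1)$ bits at every stage would be far too costly for a tower. Instead, we reduce the claims made at each stage to a few \emph{linear} statements about the configuration. These make sense whether or not the other stages are correct, so the statements from all stages can be checked together. The result is a \emph{level}, which turns $(\log s)^{O(1)}$ digits of trusted advice into $s$ digits and adds only $O(1)$ to the deficiency. Stacking $J$ levels gives the tower.
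\end{enumerate}

\section{Tests with advice}\label{section:tests}

Let $h=56(p-1)$. A \emph{frame} is a copy of $K_{h,h}$. Index both of its sides by $\mathbb Z/h\mathbb Z$. The edges $uw$ with $w-u\in\{2i,2i+1\}$ form a Hamilton cycle, which we call a \emph{team}. Divide the $h/2$ teams into seven \emph{squads} of $4(p-1)$ teams each.

An \emph{array} is a family $y=(y_e)$ of vectors, indexed by the edges of a frame, of the form $y_{uw}=y_u-y_w$. Constant families are arrays, and so is the image of an array under a linear map. Since teams are connected and spanning, \emph{two arrays that agree on a team are equal}.

Each procedure in this section takes a \emph{reference} array $y^*$, makes some random choices, and gives \emph{advice} $\alpha_e$ to certain edges. Each such edge has a test depending on $\alpha_e$ and $y_e$. An array $y$ \emph{passes} if it passes all these tests.

\begin{lemma}[Spreading correctness]\label{lemma:spread}
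There are constants $0<c<1/4$ and $N_0$ such that, for every $N\geq N_0$ and every squad, there is a procedure for arrays with values in $\Fp^N$ that uses only this squad. Its random choices include a \emph{ranking}, independent of $y^*$, which determines a set $Z\subseteq[N]$ of \emph{seeds} and is \emph{balanced} with probability at least $1-\exp(-N^{1/4})$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item for each $e$, the law of $\alpha_e$ does not depend on $y^*$;
\item if the ranking is balanced, then $|Z|\leq N^{1-c}$ and $y^*$ passes, and any passing array that agrees with $y^*$ on the coordinates in $Z$ differs from it on at most $N^{3/4}$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\lfloor3c\log N\rfloor$, with $c$ so small that $(2h^2)^L\leq N^{1/13}$. The ranking gives each coordinate $j$, independently, a rank in $\{0,\dots,L\}$, a uniform $\beta_j\in[2p-2]$ and a uniform $\eta_j\in\Fp\setminus\{0\}$. Rank $i$ has probability proportional to $2^i$. Let $Z_i$ be the set of coordinates of rank $i$, let $Z_{i,\beta}=\{j\in Z_i:\beta_j=\beta\}$, and put $Z=Z_0$. Call the ranking balanced if every $|Z_{i,\beta}|$ is within $N^{2/3}$ of its mean. Hoeffding's inequality gives the stated probability, and a balanced ranking has $|Z|\leq2^{-L}N+2pN^{2/3}\leq N^{1-c}$.

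Index the teams of the squad by $\{0,1\}\times[2p-2]$. For $1\leq i\leq L$, assign the set
$$Y_{i,\beta}=Z_{i-1}\cup Z_{i,\beta}$$
to team $(i\bmod2,\beta)$. The sets assigned to any one team are disjoint. The advice $\alpha_e$ records, for each $j$, which set of the team of $e$ contains $j$, if any. It also contains a string $r_e\in\Fp^N$. On each set $Y_{i,\beta}$ of the team, this is given by
$$r_{e,j}=\begin{cases}y^*_{e,j}&\text{if }j\in Z_{i,\beta},\\ y^*_{e,j}+\eta_j&\text{if }j\in Z_{i-1},\end{cases}$$
and its other digits are uniform. Given that $j\in Y_{i,\beta}$, the probability that $j\in Z_{i,\beta}$ is exactly $1/p$. Hence $r_e$ is uniform and independent of the recorded sets, which proves (i).

The edge $e$ tests that, on each of its sets $Y$, the strings $y_e$ and $r_e$ agree in at least $|Y|/p-3N^{2/3}$ places. For a balanced ranking, $|Z_{i,\beta}|$ is within $3N^{2/3}$ of $|Y_{i,\beta}|/p$, so $y^*$ passes.

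Suppose that $y$ passes, and let $E_i$ count the coordinates in $Z_i$ at which the arrays $y$ and $y^*$ differ. Take an edge $e$ of team $(i\bmod2,\beta)$. At most $E_{i-1}$ of its agreements on $Y_{i,\beta}$ lie in $Z_{i-1}$, so $y_e$ differs from $y^*_e$ in at most $6N^{2/3}+E_{i-1}$ places of $Z_{i,\beta}$. Any coordinate at which the arrays differ is detected by some edge of each team. Therefore
$$E_i\leq h^2(6N^{2/3}+E_{i-1}).$$
If $E_0=0$, this gives $\sum_iE_i\leq12N^{2/3}(2h^2)^L\leq N^{3/4}$.
\end{proof}

For arrays of low-degree polynomials the remaining errors can be corrected. Two such arrays \emph{agree at} a point $q$ if $y_e(q)=y^*_e(q)$ for every $e$.

\begin{lemma}[Reducing the number of points]\label{lemma:curve}
Let $|\K|=p^a\geq6B\Delta$, and suppose that $N=4aB\Delta$ satisfies $N\geq N_0$ and $N^{1-c}\leq B'\leq B$. For every squad, there is a procedure for arrays of polynomials of degree at most $\Delta$ on $\K^m$, which takes $B$ \emph{input points} and produces $B'$ \emph{output points}. It makes one use of Lemma \ref{lemma:spread}, and its tests may depend on the input points. Moreover:
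\begin{enumerate}[label=(\roman*)]
\item for each $e$, the law of $\alpha_e$ depends on neither $y^*$ nor the input points;
\item the output points are uniform and independent, whatever $y^*$ and the input points are;
\item if the ranking is balanced, then $y^*$ passes, and any passing array that agrees with $y^*$ at the output points agrees with it at the input points.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix disjoint sets $I,I',Q\subseteq\K$ of sizes $B$, $B$ and $4B\Delta$. Let $\gamma:\K\to\K^m$ be the curve of degree less than $2B$ that maps $I$ to the input points and $I'$ to $B$ independent uniform points. Using a basis of $\K$ over $\Fp$, regard $(y_e(\gamma(t)))_{t\in Q}$ as a string of $N$ digits, and apply Lemma \ref{lemma:spread} to these strings. The advice consists of $\gamma|_{I'}$ and the advice from that lemma, so (i) holds.

Choose, as a function of the ranking, a set $Q'\subseteq Q$ of size $B'$ that covers all the seeds when the ranking is balanced. The output points are $\gamma|_{Q'}$. By interpolation, any $B$ values of $\gamma$ outside $I$ are uniform and independent, which gives (ii).

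In (iii), Lemma \ref{lemma:spread} shows that $y_e\circ\gamma$ and $y_e^*\circ\gamma$ agree on all but $N^{3/4}\leq B$ elements of $Q$. They have degree less than $2B\Delta$, so they are equal, and in particular they agree on $I$.
\end{proof}

We call this procedure a \emph{reduction}. Its output points must be hidden from the squad that performs it, which leads to the following way of combining reductions.

\medskip\noindent\textbf{Alternation.} Consider a chain or a binary tree of reductions, in which the input points of each are determined by the output points of those immediately before it. Append those output points to its advice, and use two squads alternately, according to depth. Expose the random choices one reduction at a time. Each part of the advice of a fixed edge $e$ comes either from a reduction by its own squad or from the output of a reduction by the other squad. By (i) and (ii) respectively, it has a fixed law given all earlier reductions. So \emph{the parts of the advice of $e$ are independent, and their laws do not depend on the reference arrays or the initial points.}

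\medskip
Call a procedure \emph{discreet} if, for each edge $e$, the law of $\alpha_e$ is at most $O(1)$ times a law that does not depend on the reference.

\begin{lemma}[Equality test]\label{lemma:equality}
For every $m$ and any two squads, there is a discreet procedure for arrays with values in $\Fp^m$, using only these squads, such that $y^*$ is always the only array that passes. The advice of an edge takes at most $p^{O(m^3)}$ values. The implied constants do not depend on $m$.
\end{lemma}

\begin{proof}
Identify $y_e$ with the linear polynomial $q\mapsto\sum_jq_jy_{e,j}$, over any extension of $\Fp$. We maintain a list of $B$ points of $\Fp^m$, with $B$ a power of two, such that agreement at these points implies $y=y^*$ for passing arrays. The first list is the standard basis, padded with zeros.

While $B$ exceeds a suitable constant $B_0$, apply a reduction with $\Delta=1$, $a=\lceil\log_p6B\rceil$ and $B'=\lfloor B/2a\rfloor$. Each output point is a $\K$-linear combination of $a$ points of $\Fp^m$, namely its components in a basis of $\K$. These form the next list, padded to length $B/2$. Alternate the two squads. When $B\leq B_0$, give each edge $e$ of the next squad the last output points and the values of $y^*_e$ on the list, and let it compare these with the values of $y_e$. Finally, condition on all rankings being balanced.

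By Lemma \ref{lemma:curve}(iii), $y^*$ is the only array that passes. Before conditioning, alternation shows that the advice of an edge has a fixed law apart from at most $B_0$ final digits. These cost a factor of at most $p^{B_0}$. The conditioning costs a factor of at most $\prod_{i\geq0}(1-\exp(-2^{i/4}))^{-1}=O(1)$. The bound on the size of the advice is immediate.
\end{proof}

\section{Delivering advice}\label{section:delivery}

\subsection{The graph and its stages}

Take a set of \emph{classes}, and colour each pair of classes with an element of $\{0,1\}^2$, so that any three classes have a common neighbour in each colour. A random colouring works if the number of classes is a large constant. The first coordinate of a colour is its \emph{parity}.

Each colour forms a connected graph, and any two of its pairs that meet lie in monochromatic triangles sharing a pair. We may therefore order the pairs of each colour so that every pair but the first lies in a monochromatic triangle with an earlier pair.

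Each class consists of $h$ \emph{types}, and each type consists of $2M$ vertices, called its \emph{copies}. The constant $M$ is chosen in Section \ref{section:levels}. Let $\Gamma$ be the complete multipartite graph whose parts are the classes. A \emph{link} is a pair of types in different classes. Every edge lies over a link, and both inherit the colour of their pair of classes. The links between two classes form a frame, so each link belongs to a squad. Choosing one copy of each of these types gives a frame in $\Gamma$. All edges over a link will receive the same advice.

\begin{definition}[Stage]\label{def:stage}
A \emph{stage} has a \emph{working} colour, one or two other \emph{receiving} colours, and a \emph{piece length} $n'$. It has a string $\omega$, its \emph{label}, which determines a \emph{message} $m_f(\omega)$ for every link $f$ of a receiving colour. The label also contains disjoint substrings, called \emph{fillers}, on which the messages do not depend. The space of the stage is a direct sum of \emph{components}. Each component consists of at most $M$ \emph{pieces} of $n'$ digits, and $v^\pi$ denotes piece $\pi$ of $v$. Each component involves classes $U,U',H$, where $\{U,H\}$ and $\{U',H\}$ have the working colour, and has \emph{targets} $g_u=g_u(\omega)$ for $u\in U\cup U'$.
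\begin{enumerate}[label=(\alph*)]
\item There is one \emph{label component}. Here $\{U,U'\}$ is the first pair of the working colour, and all targets are $0$.
\item There is a \emph{copying component} for each later pair $\{U,U'\}$ of the working colour, with $\{U,H\}$ an earlier pair. The target is $\omega$ on $U$ and $0$ on $U'$.
\item There is a \emph{delivery component} for each link $f$ of a receiving colour, with $f$ joining $U$ to $U'$. The target is $m_f(\omega)$ on one type of $f$, is $0$ on the other, and is a separate filler on each remaining type.
\end{enumerate}
The planted values are as follows. A component of kind (b) or (c) has a \emph{secret} $\xi\in\Fp^{n'}$. We put $x_u=g_u$ on $U\cup U'$, and $x_w^\pi=-\xi$ when $w$ is copy $\pi$ of a type of $H$. The label component has secrets $\xi$ and $\xi'$, for $U$ and $U'$ respectively. We put $x_u=\omega$ on $U$ and $x_u=0$ on $U'$. In $H$ we put $x^\pi_w=\omega^\pi-\xi$ on copy $\pi$, and $x_w^\pi=-\xi'$ on copy $M+\pi$. All remaining digits, at all vertices of $\Gamma$, are \emph{free}: they are uniform and independent of everything else.
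\end{definition}

Each component gives two \emph{jobs}, one for $U$ and one for $U'$. The \emph{helpers} of piece $\pi$ are the copies numbered $\pi$ in $H$, except that the job for $U'$ in (a) uses those numbered $M+\pi$. A job with secret $\xi$ is \emph{fulfilled} if
\begin{equation}\label{eq:job}
(x_u-x_w-g_u)^\pi=\xi
\end{equation}
for every $u$ in its class, every piece $\pi$ and every helper $w$ of $\pi$. The relevant edges split into boundedly many \emph{frames of the job}, one for each piece and each copy number of $u$.

The planted configuration fulfils every job. Conversely, suppose that some configuration fulfils both jobs of a component. In case (a) it is constant on $U$ and on $U'$, so all edges of the first pair read the same label. In case (b), all edges of $\{U,U'\}$ read $\omega$. In case (c), all edges over $f$ read $m_f(\omega)$. Note that the jobs in (a) place no restriction on the value of the label. This is how new randomness enters at each stage.

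\subsection{The messages for a stage}

Let $n$ be large. Put $k=\lceil\log^2n\rceil$, $\Delta=4pk$ and $a=\lceil\log_pn\rceil$, and let $|\K|=p^a$. Let $b$ be the least power of two exceeding $(\log n)^{C_1}$, and put $B=\lceil(2b)^{1-c}\rceil$. We choose the constant $C_1$ so that
\begin{equation}\label{eq:parameters}
B\geq\log^5n,\qquad B^c\geq8a\Delta,\qquad B\log^4n\leq b.
\end{equation}
In particular, Lemma \ref{lemma:curve} reduces $2B_*$ points to $B_*$ whenever $B\leq B_*\leq(\log n)^{O(1)}$.

Fix a linear encoding $\Fp^b\to\Fp^{2b}$ under which every non-zero string has more than $(2b)^{3/4}$ non-zero digits; a random linear map will do. Let $n_t=2^tb$. For $y\in\Fp^{n_t}$, encode each of its $2^t$ blocks of length $b$, and let $\widetilde y$ be the multilinear extension of the result, regarded as a polynomial on $\K^{3k}$.

The next lemma reduces each job to a statement about $B$ points. It is essential that the messages have length linear in $n_t$.

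\begin{lemma}[Messages]\label{lemma:messages}
There are integers $C'\leq C$, independent of $M$, with the following property. For any stage of piece length $n_t\leq n$, where $t\geq1$, each $\omega\in\Fp^{Cn_t}$ determines secrets for the stage, $B$ \emph{root points} for each job, and a message $m_f(\omega)\in\Fp^{C'n_t}$ for each link $f$ of the working colour. Enough digits of $\omega$ are left unused to serve as fillers for delivering these messages. For each job, each link $f$ of that job has a test depending on $m_f$ and a vector in $\Fp^{n_t}$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item for every $\omega$ and every job, with secret $\xi$, the constant array $\xi$ passes, and it is the only passing array $y$ such that $\widetilde y$ agrees with $\widetilde\xi$ at the root points;
\item for uniform $\omega$ and any $f$, the tuple consisting of $m_f$ and all the secrets is within $n^{-2}$ of uniform, and if $f$ is in one of squads 4--7, the root points may be included in this tuple;
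\item the secrets, root points and messages are computed from $\omega$ by a circuit of width $n^{O(1)}$ and depth $(\log n)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe an idealised random procedure. Choose the secrets uniformly, and treat the jobs independently. For a job with secret $\xi$, let squad 1 apply Lemma \ref{lemma:spread} to each encoded block, with the constant array $\xi$ providing the reference. Regard the seeds of a block as Boolean points at which $\widetilde y$ is to be evaluated, and pad or truncate their list to length $B$.

Place the blocks at the leaves of a binary tree. At each internal node, reduce the $2B$ points from its children to $B$ points, with reference $\widetilde\xi$. Alternate squads 2 and 3. At a parent of two leaves, the input points are described in the advice by the indicator sequences of the two seed sets. The root points are the output at the root.

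Suppose that all rankings are balanced. Then $\xi$ passes. If $y$ passes and $\widetilde y$ agrees with $\widetilde\xi$ at the root points, then Lemma \ref{lemma:curve}, applied down the tree, gives agreement at all seeds. By Lemma \ref{lemma:spread}, the encodings of $y_e$ and $\xi$ differ in at most $(2b)^{3/4}$ digits of each block. Hence $y_e=\xi$ for all $e$.

By Lemma \ref{lemma:spread}(i) and alternation, the advice of one link consists of independent parts, whose laws do not depend on the secrets. Each part is either uniform or a sequence of independent, identically distributed symbols. The latter are the records of a team's sets and the seed indicators. The root points are uniform given the secrets, and squads 4--7 receive no advice.

We now implement this procedure using a uniform string $\omega$. A balanced ranking of length $N$ has $O(2^{i-L}N+N^{2/3})$ symbols of rank $i$, each of probability $\Omega(2^{i-L})$. It therefore has probability at least $p^{-O(N)}$, and so does the record it gives to any team. For a block, the seed indicator of a balanced ranking has probability at least $p^{-O(B\log b)}$. Apply Lemma \ref{lemma:coding} with $K\geq B$ of these respective orders, taking $\mathcal Y$ to be the sequences that arise from balanced rankings.

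Generate each ranking from its own digits of $\omega$ by Lemma \ref{lemma:coding}(i), and replace it by a fixed balanced ranking if it is unbalanced. Store each non-uniform part of the advice by Lemma \ref{lemma:coding}(ii), choosing a preimage by reducing $3K$ further digits of $\omega$ modulo the size of the fibre. Let $m_f$ be the concatenation of all the advice of $f$, padded with further digits of $\omega$. For every $\omega$, the rankings are now balanced and the messages decode correctly, so (i) holds. There are $O(n)$ departures from the idealised procedure and from exact uniformity, each of distance $O(\exp(-B^{1/4}))$. This gives (ii).

Each block uses $O(b)$ digits of $\omega$ and of the messages. Each internal node uses $O(B\log^3n)$ digits, which is $O(b)$ by \eqref{eq:parameters}. The numbers of jobs and links do not depend on $M$, so the lengths are as stated. Finally, the tree has depth at most $\log n$. The work at a node takes time polynomial in $b$, apart from evaluations of $\widetilde\xi$. Each of these is a sum of at most $2n$ short products in $\K$, and can be computed in depth $(\log n)^{O(1)}$. This proves (iii).
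\end{proof}

\subsection{Levels}\label{section:levels}

A \emph{level} has a parity $\iota$ and a large size $s$. Put $n=2s$, and choose $T$ with $s\leq n_T<2s$. The level consists of stages $1,\dots,T$, where stage $t$ has piece length $n_t$ and working colour $(\iota,t\bmod2)$.

Choose independent uniform strings $\omega_t\in\Fp^{Cn_t}$ for $t\leq T$. The secrets and root points of stage $t$, and the messages that it uses, are obtained from $\omega_t$ by Lemma \ref{lemma:messages}. For $t<T$, stage $t$ has label $\omega_{t+1}$ and delivers the messages $m_f(\omega_{t+1})$ to the working colour of stage $t+1$.

Stage $T$ delivers to both colours of the opposite parity. Its label $z$, and its message functions $m_f(z)\in\Fp^{n_T}$, are supplied from outside and are \emph{arbitrary}. We allow $z$ to have $(2h+2)\lambda$ pieces, where $\lambda$ is the number of links, and we fix $M=\max(2C,(2h+2)\lambda)$.

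In each job, an edge applies the test of Lemma \ref{lemma:messages} to the left-hand side of \eqref{eq:job}. It reads its message from the delivery component for its link in the previous stage. It computes a non-zero target from the label that it reads in the component of kind (a) or (b) for its own pair of classes.

The remaining tests use a short piece of trusted advice $\sigma_f$ for each link $f$ of parity $\iota$. This has three parts.

\medskip\noindent\textbf{Initial data.} If $f$ has the working colour of stage 1, it receives $m_f(\omega_1)$. If $f$ is in one of squads 4--7, it receives the root points of all stages whose working colour is its own.

\medskip\noindent\textbf{Circuit tests.} For each $t<T$, consider a circuit with input $\omega_{t+1}$ whose output consists of
\begin{itemize}
\item the blockwise encoding of every piece of every target of stage $t$, each placed on its own subcube;
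\item the root points of each job of stage $t+1$, and the values at those points of $\widetilde\xi$, where $\xi$ is the secret of that job. We call these the \emph{root data} of $\omega_{t+1}$.
\end{itemize}
By Lemma \ref{lemma:messages}(iii), we may take this circuit to have width at most $2^k$ and depth $(\log n)^{O(1)}$. Let $P_0,\dots,P_R$ be its polynomials from Lemma \ref{lemma:circuit}. Each digit of the root data is a value of $P_R$. So is each $\widetilde{g_u^\pi}(q)$, where $q$ is a root point of the corresponding job of stage $t$. Let $Q_R$ list the points at which these values occur, padded to a length $B_*$ with $B\leq B_*\leq(\log n)^{O(1)}$.

Given $Q_i$, Lemma \ref{lemma:circuit}(ii) supplies $2B_*$ points at which $P_{i-1}$ determines $P_i|_{Q_i}$. Reduce these to a list $Q_{i-1}$ of $B_*$ points, with the constant array $P_{i-1}^{\omega_{t+1}}$ as reference. These reductions are performed on one frame of the first pair of the working colour, alternating squads 4 and 5. Each edge computes its polynomials from the label that it reads. We condition on all rankings being balanced, and give $Q_0$ to squads 6 and 7 of this frame.

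\medskip\noindent\textbf{Equality tests.} Squads 6 and 7 apply Lemma \ref{lemma:equality} to each of the following lists. In each case the reference is the planted value of the list.
\begin{enumerate}[label=(E\arabic*)]
\item The stages $t<T$ of a given working colour have the same jobs and frames. For each such job and frame, with piece $\pi$, take \emph{one} list containing $\widetilde{x_e^\pi}(q)$ for all these stages and all root points $q$ of the job in each of them.
\item For each working colour, on the frame used for the circuit tests, take \emph{one} list containing $P_0|_{Q_0}$ for all stages $t<T$ of that colour. Here $P_0$ is computed from the label read by $e$.
\item For each job of stage $T$ and each of its frames, let $y_e$ be the left-hand side of \eqref{eq:job}, and take the list of values of $\widetilde y_e$ at the root points.
\end{enumerate}
There are only $O(1)$ equality tests in the level. The reference in (E3) is determined by a secret and its root points, and so does not involve $z$.

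Encode the advice of $f$ for the circuit and equality tests, taken together, by Lemma \ref{lemma:flat}. Let $\sigma_f$ consist of this string and the initial data. Write $\rho$ for $\omega_1,\dots,\omega_T$ together with the random choices used to produce $\sigma=(\sigma_f)$. Thus $\sigma$ is a function of $\rho$, which is independent of $z$.

\begin{prop}[One level]\label{prop:level}
There is a constant $C_2$ such that the following hold for all large $s$.
\begin{enumerate}[label=(\roman*)]
\item Each $\sigma_f$ has at most $(\log s)^{C_2}$ digits. The tests of an edge $e$ over $f$ depend only on $(x_e,\sigma_f)$, and the planted configuration passes them.
\item Suppose that a configuration passes all tests, for some $\sigma$ in the support of the advice. Then it is constant on some class in the label component of stage $T$. Moreover, there is a string $z$ such that, for every link $f$ of the opposite parity, all edges over $f$ read $m_f(z)$ in their delivery component.
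\item Let $e$ be an edge of parity $\iota$ over $f$. There is a string $W_e=W_e(\rho)$ with $\df(W_e)=O(1)$ such that the planted $(x_e,\sigma_f)$ corresponds, under a fixed bijection, to the following tuple: $W_e$; some uniform digits independent of $(\rho,z)$; and $z$, if $e$ has the working colour of stage $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from the construction, as $T$, $R$, $b$ and the lengths of all lists are $(\log n)^{O(1)}$.

For (ii), choose an outcome $\rho^*$ that gives the advice $\sigma$, and mark the quantities derived from it with a star. The lists in (E1) and (E2) are linear functions of $x_e$, with the same function used throughout a frame. They are therefore arrays \emph{for every configuration}. By Lemma \ref{lemma:equality}, they equal their starred values.

We show by induction on $t$ that there is a string $\omega_t$, with the same root data as $\omega_t^*$, such that the edges working in stage $t$ use the messages $m_f(\omega_t)$. For $t=1$, take $\omega_1=\omega_1^*$. Assume the statement for some $t<T$, and take the secrets of stage $t$ from $\omega_t$.

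Consider a frame of a job in the label component. By (E1), at each root point $q$ we have
$$\widetilde{x_e^\pi}(q)=\widetilde{\xi^*}(q)=\widetilde\xi(q).$$
Lemma \ref{lemma:messages}(i) shows that both jobs of this component are fulfilled. Thus all edges of the first pair read the same label, which we call $\omega_{t+1}$.

The polynomials in the circuit tests now form constant arrays. By (E2), $P_0^{\omega_{t+1}}$ and $P_0^{\omega_{t+1}^*}$ agree on $Q_0$. Applying Lemmas \ref{lemma:curve}(iii) and \ref{lemma:circuit}(ii) in turn, we find that the two versions of $P_i$ agree on $Q_i$ for every $i$. The case $i=R$ says that $\omega_{t+1}$ and $\omega_{t+1}^*$ have the same root data. It also says that they give the same values $\widetilde{g_u^\pi}(q)$ at the root points of stage $t$.

Take the copying components in order, and then the delivery components. In each job, either the target is zero, or the edges involved are already known to read $\omega_{t+1}$. So the vectors being tested on a frame form the array $y_{uw}=(x_u-x_w-g_u(\omega_{t+1}))^\pi$. By (E1) and the previous paragraph, $\widetilde y$ agrees with $\widetilde{\xi^*}$, and hence with $\widetilde\xi$, at the root points. The job is fulfilled by Lemma \ref{lemma:messages}(i). In particular, the messages $m_f(\omega_{t+1})$ are delivered, which completes the induction.

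At stage $T$, take the components in the same order. As before, the vectors tested in each job form arrays once the earlier components have been dealt with. Now (E3) gives agreement at the root points directly. All jobs are therefore fulfilled, and (ii) follows.

For (iii), any digit of $x_e$ that involves a free digit is uniform and independent of everything else. The other digits arise as follows, for each stage $t$ whose working colour is that of $e$.
\begin{itemize}
\item The edge reads the label of stage $t$ exactly once. This is $\omega_{t+1}$ or $z$.
\item In a component of stage $t$ where $e$ joins $H$ to $U\cup U'$, it sees at most one non-free piece. This is a secret of that component plus a function of the label. Subtracting that function is a bijection, and leaves the secret.
\item If $t>1$, then in stage $t-1$ it reads $m_f(\omega_t)$. For each other link between its two classes, it also reads a string masked by a separate filler from $\omega_t$.
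\end{itemize}
Let $V_e$ consist of these strings, other than $z$, together with the initial data of $f$. The relevant values of $t$ all have the same parity. Thus the labels $\omega_{t+1}$ read by $e$ are independent of the strings $\omega_t$ that generate the rest of $V_e$. By Lemma \ref{lemma:messages}(ii), $V_e$ is within $Tn^{-2}$ of uniform. It has $O(n)$ digits, so $\df(V_e)=O(1)$ by (D2).

Now fix $\omega_1,\dots,\omega_T$. By alternation, the advice of $f$ from the circuit tests has a fixed law before conditioning. There are $(\log n)^{O(1)}$ rankings involved, each unbalanced with probability at most $\exp(-B^{1/4})$, so conditioning costs a factor of at most 2. Each of the $O(1)$ equality tests is discreet. By (D3), the remaining part of $\sigma_f$ has mutual information $O(1)$ with $V_e$. Its deficiency is at most 1 by Lemma \ref{lemma:flat}. Appending it to $V_e$ gives $W_e$, and (D1) completes the proof.
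\end{proof}

\section{Proof of Theorem \ref{main}}\label{section:proof}

\begin{proof}[Proof of Proposition \ref{prop:partite}]
Let $s_0$ be a large constant and put $s_j=\lfloor2^{s_{j-1}^{1/C_2}}\rfloor$. The numbers $t_j=s_j^{1/(2C_2)}$ satisfy $t_j\geq2^{t_{j-1}}$, so $s_J\geq\twr(J)$. For $1\leq j\leq J$, take a level of size $s_j$ and parity $j\bmod2$, using independent random choices $\rho_j$. Its advice $\sigma^{(j)}$ has at most $s_{j-1}$ digits per link. Let $G$ be the direct sum of all components of all levels.

Level $j$ is to deliver $\sigma^{(j+1)}$, which is taken to be empty when $j=J$. Pad each $\sigma_f^{(j+1)}$ with uniform digits to the last piece length of level $j$. Encode the whole resulting tuple in $\lambda+1$ pieces by Lemma \ref{lemma:flat}, and append uniform fillers. This is the last label $z_j$ of level $j$, and the functions $m_f$ decode it. We have $\df(z_j)\leq1$, and \emph{every} string decodes to a padded tuple in the support of $\sigma^{(j+1)}$.

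Fix an edge $e$. In a level of the opposite parity, it sees its advice for the next level, together with padding, strings masked by fillers, and free digits. Hence, by Proposition \ref{prop:level}(iii), its whole view corresponds bijectively to a subtuple of
$$\big(W_e(\rho_j),\,z_j\big)_{j\text{ of the parity of }e},$$
together with independent uniform digits. Each $z_j$ is generated from $\rho_{j+1}$ and fresh randomness, so all these entries are independent. Therefore $\df(x_e)=O(J)$.

The advice $\sigma^{(1)}$ takes $O(1)$ values, so conditioning on it lowers entropies by $O(1)$ on average. Fix a value for which $\sum_e\df(x_e)$ is still $O(J)$, and condition on it. Let $A_e$ be the set of views that pass all tests of $e$, where level 1 uses this fixed advice and each later level uses the advice read from the level before. Then (i) holds.

If a configuration has all its views in the sets $A_e$, then Proposition \ref{prop:level}(ii) applies to each level in turn. In particular, two specified vertices agree on a component with at least $s_J$ digits. The proportion of such configurations is at most $p^{-s_J}$, which proves (ii).
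\end{proof}

It remains to combine the sets $A_e$ into one set.

\begin{proof}[Proof of Theorem \ref{main}]
Extend each class of $\Gamma$ to an odd cycle in which it is an independent set. Let $F$ be the join of these cycles and a copy of $K_8$, and put $\ell=|V(F)|$. Then $\Gamma$ is an induced subgraph of $F$. Deleting any vertex lowers the chromatic number of $F$, so every homomorphism from $F$ to itself is an automorphism.

Take $G$ and the sets $A_{uv}$ from Proposition \ref{prop:partite}, with $A_{vu}=-A_{uv}$, and put $A_{uv}=G$ for the other edges of $F$. Writing $\mathbf e_w$ for the standard basis of $\Fp^{V(F)}$, let
$$A=\bigcup_{(u,v):\,uv\in E(F)}A_{uv}\times\{\mathbf e_u-\mathbf e_v\}\subseteq G\times\Fp^{V(F)}.$$

\begin{nclaim}
If $(x_w,\tau_w)_{w\in V(F)}$ is an instance of $\cL_F$ in $A$, then $\tau_w=\tau+\varsigma\,\mathbf e_{\theta(w)}$ for some vector $\tau$, sign $\varsigma$ and automorphism $\theta$ of $F$.
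\end{nclaim}
\begin{proof}[Proof of Claim]
Translate so that $\tau_{w_0}=0$ for a vertex $w_0$ of the $K_8$. Every other $\tau_w$ is then a difference of two basis vectors, and adjacent vertices have distinct vectors with intersecting supports. The other seven vertices of the $K_8$ give at least four distinct supports, which must share an element $v_0$. Every remaining support meets these four, and so also contains $v_0$.

Write $\tau_w=\varsigma_w(\mathbf e_{\theta(w)}-\mathbf e_{v_0})$ for $w\neq w_0$. If $p$ is odd, adjacent vertices with different values of $\theta$ have the same sign, as otherwise their difference would have support of size three. Comparing with the seven vertices above shows that all signs agree. If $p=2$, signs are immaterial. On setting $\theta(w_0)=v_0$, the definition of $A$ shows that $\theta$ is a homomorphism, and hence an automorphism.
\end{proof}

By the claim, each instance gives a configuration $(\varsigma x_{\theta^{-1}(w)})_w$ whose views lie in the sets $A_{uv}$. Thus $\Lambda_{\cL_F}(A)\leq2\,\ell!/\twr(J)$.

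On the other hand, extend the planted configuration to $F$ by independent uniform values, and put $\tau_w=\mathbf e_w$. This is a random instance in $A$, each of whose forms has deficiency $O(J)$. By (D4), a set of density at most $\epsilon$ contains one of these forms with probability $O(J/\log(1/\epsilon))$. This is less than 1 when $J$ is a small constant multiple of $\log(1/\epsilon)$. So $A$ cannot be made $\cL_F$-free by deleting such a set, which proves the lower bound. Taking the product of $A$ with a vector space gives examples in all larger dimensions.

For the upper bound, we recall the reduction of \cite{ksv1}. Given $A\subseteq\Fp^n$, form a graph on $V(F)\times\Fp^n$ by joining $(u,x)$ to $(v,y)$ when $u<v$, $uv\in E(F)$ and $y-x\in A$. Every copy of $F$ in this graph projects isomorphically onto $F$, and so comes from an instance. Let $m=|E(F)|$. If $\Lambda_{\cL_F}(A)\leq1/\twr(\lceil C_0\log(1/\epsilon)\rceil)$, then Fox's theorem \cite{fox} destroys all copies by removing at most $\epsilon p^{2n}/m$ edges. Delete from $A$ every element that is the difference $y-x$ of at least $p^n/m$ removed edges. At most $\epsilon p^n$ elements are deleted. A surviving instance would have $p^n$ edge-disjoint translates, fewer than $p^n$ of which contain a removed edge, and this is impossible.
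\end{proof}

\section{Discussion}

The deficiency of the planted views arises almost entirely from the last few reductions and the final comparison in each equality test. The other tests reject only a very small proportion of views. Each level therefore costs a constant factor in $\epsilon$ and gains one exponential in $1/\delta$. This is the same rate of exchange as in Fox's entropy increment argument, which is why the two bounds in Theorem \ref{main} match.

The graph $F$ is large, and no attempt has been made to reduce its size. The construction needs many edge-disjoint spanning subgraphs, so it says nothing about small systems such as $\cL_{K_4}$ or four-term arithmetic progressions. In view of Theorem \ref{thm:poly}, it would be interesting to know where polynomial removal first fails, and whether any system has growth strictly between polynomial and tower type.

Finally, the argument uses the vector space structure throughout, both to split $G$ into components and to form multilinear extensions. It does not apply to cyclic groups of large prime order, and it leaves open whether Green's triangle removal lemma needs tower-type bounds there.

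\appendix
\section{Proofs of the preliminary lemmas}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lemma:flat}]
Give each $y$ in the support $\lceil p^m\Prob(Y=y)/2\rceil$ preimages. This uses at most $p^m/2+p^{m-1}\leq p^m$ strings. Map the remaining strings into the support arbitrarily. Every string is then chosen with probability at most $2p^{-m}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:coding}]
Partition $[0,1)$ into intervals of lengths $\Prob(Y=y)$, with the sequences $y$ in lexicographic order. Read a string as a base-$p$ fraction, and let $D$ return the sequence whose interval contains it. Both $D$ and the endpoints of the intervals can be computed one symbol at a time in exact arithmetic, which gives (iii).

The number of preimages of $y$ is within 1 of $p^{2K}\Prob(Y=y)$, and so is positive for $y\in\mathcal Y$. Since $|\mathcal Y|\leq p^K$, this gives (i). Taking a uniform preimage turns the image of a uniform string back into a uniform string, so (ii) follows from (i).
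\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:circuit}]
Index each layer by $\{0,1\}^k$. Let $\chi_v$ be the multilinear extension of the indicator of $v\in\{0,1\}^k$, and let $V$ and $V'$ be the multilinear extensions of two consecutive layers. Suppose that digit $v$ of the later layer is obtained by applying $\varphi_v$ to digits $l(v)$ and $r(v)$ of the earlier one. Write $\varphi_v$ as a polynomial of degree less than $p$ in each variable. For $q_1,q_2,q_3\in\K^k$, put
$$S(q_1,q_2,q_3)=\sum_v\chi_v(q_1)\,\chi_{l(v)}(q_2)\,\chi_{r(v)}(q_3)\,\varphi_v\big(V(q_2),V(q_3)\big).$$
This has degree at most $3k+2(p-1)k\leq4pk$, and each of its values is determined by the point and two values of $V$. Moreover,
$$V'(q_1)=\sum_{q_2,q_3\in\{0,1\}^k}S(q_1,q_2,q_3).$$
Summing out the $2k$ variables one at a time gives $2k$ further polynomials, ending with $V'$. Each value of one of these is the sum of two values of the one before. Concatenating these sequences over all layers proves the lemma.
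\end{proof}

\end{document}
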